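\documentclass{amsart}
\usepackage{amssymb}
\title[Boundary problems for Rockland operators]{Fredholm property and index of boundary value problems for Rockland operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\newcommand{\pf}{{\em Proof}: }
\newcommand{\eop}{\hfill$\Box$\medskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\Rc}{{\mathcal R}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\Bf}{{\mathfrak B}}
\newcommand{\Hf}{{\mathfrak H}}
\newcommand{\Wf}{{\mathfrak W}}
\newcommand{\bP}{\boldsymbol{\Psi}}
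\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\begin{abstract}
Let $M$ be a compact domain with noncharacteristic boundary in a filtered manifold, and let $P$ be a Rockland differential operator of any order. We show that the Calder\'on projector of $P$ lies in the filtered pseudodifferential calculus of $\partial M$. We deduce that a boundary problem for $P$ is Fredholm if and only if a model problem on the half-line is uniquely solvable in every nontrivial irreducible representation of the osculating groups of $\partial M$. The C$^*$-algebra of boundary symbols has no K-theory, and therefore the symbols of such a problem determine an element of $K^0(T^*\dot M)$, where $\dot M$ is the interior. We prove that its topological index is the Fredholm index. This extends the Shapiro--Lopatinskii criterion and the Atiyah--Bott index theorem from elliptic to Rockland operators. On a contact three-manifold, a Rockland operator $\Delta_H+iaT$ admits a Fredholm boundary condition exactly when $\cos(\pi a/2)$ has a continuous logarithm on $\partial M$.
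\end{abstract}
\maketitle

\section{Introduction}

\subsection{Rockland operators}
A {\em filtered manifold} is a manifold $\Omega$ with subbundles $0=H^0\subset H^1\subset\dots\subset H^r=T\Omega$ such that the bracket of a section of $H^i$ with a section of $H^j$ is a section of $H^{i+j}$. Contact manifolds, foliated manifolds and equiregular sub-Riemannian manifolds are examples. Sections of $H^j$ are counted as differential operators of order $j$, and the word {\em order} will always have this meaning.

The bracket makes $\g_x=\bigoplus_jH^j_x/H^{j-1}_x$ a graded nilpotent Lie algebra. Its simply connected group $G_x$ is the {\em osculating group}. It carries dilations $\delta_\lambda$, and we write $G\Omega$ for the bundle of these groups. Let $P:C^\infty(\Omega,E)\to C^\infty(\Omega,F)$ be a differential operator of order $m\geq1$. Freezing the coefficients of its leading part gives $p_x\in U(\g_x)\otimes\mathrm{Hom}(E_x,F_x)$. We assume throughout that $P$ is a {\em Rockland operator}: for all $x$, both $p_x$ and $p_x^*$ are injective on the smooth vectors of every nontrivial irreducible unitary representation of $G_x$. For $r=1$ this is ellipticity.

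On a closed manifold such an operator is Fredholm, and its index is known by the work of van Erp \cite{vE1}, Baum and van Erp \cite{BvE} and Mohsen \cite{Mo1}. On a manifold with boundary two questions arise. Which boundary conditions give a Fredholm problem, and what is its index? For elliptic operators the answers are the Shapiro--Lopatinskii condition and the index theorem of Atiyah and Bott \cite{AB}, extended by Boutet de Monvel \cite{BdM}. We answer both questions for Rockland operators.

\subsection{The boundary symbol}
Let $M=\{t\geq0\}$ be a compact domain in $\Omega$, with interior $\dot M$ and boundary $N=\{t=0\}$, where $t\in C^\infty(\Omega)$. The manifold $\Omega$ may be any neighborhood of $M$. We assume that $N$ is {\em noncharacteristic}, that is, $dt$ does not vanish on $H^1_y$ for any $y\in N$. We fix a section $X$ of $H^1$ with $Xt=1$ near $N$. Its flow gives a collar with coordinates $(t,y)$. On the collar we take all bundles and hermitian metrics to be pulled back from $N$, and the volume density to be $dx=dt\,dy$.

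The bundles $H^j\cap TN$ make $N$ a closed filtered manifold. Its osculating algebra $\g'_y$ is an ideal of $\g_y$, and $\g_y=\R X\oplus\g'_y$. The corresponding groups $G'_y$ are the fibers of $GN$. Put $\gamma_ku=X^ku|_N$ and $\gamma=(\gamma_0,\dots,\gamma_{m-1})$. A {\em boundary problem} is an operator
\begin{equation}\label{bvp}
\A=\begin{pmatrix}P\\B\gamma\end{pmatrix}:C^\infty(M,E)\longrightarrow C^\infty(M,F)\oplus\bigoplus_jC^\infty(N,F_j).
\end{equation}
Here $B=(B_{jk})$ is a finite matrix, and $B_{jk}$ is a differential or filtered pseudodifferential operator on $N$ of order $m_j-k$.

Let $\pi$ be a nontrivial irreducible unitary representation of $G'_y$ on $\V_\pi$. The principal symbol $\sigma_\pi(B)$ acts on smooth vectors (see Section~\ref{calc}). The representation $\rho$ of $G_y$ induced by $\pi$ acts on $L^2(\R,\V_\pi)$ by
\begin{equation}\label{rho}
\rho(X)=\frac d{ds},\qquad \rho(Y)=\pi(e^{s\operatorname{ad}X}Y)\quad(Y\in\g'_y).
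\end{equation}
So $\rho(p_y)$ is an ordinary differential operator whose coefficients are operator-valued polynomials in $s$. Let $\N_\pi$ be the space of all $u\in C^\infty([0,\infty),\V_\pi^\infty\otimes E_y)$ such that $\rho(p_y)u=0$ and $\rho(D)u$ is square integrable for every $D\in U(\g_y)$. For such $u$ put $\gamma u=(u(0),\dots,u^{(m-1)}(0))$. We call $\A$ {\em regular} if
\begin{equation}\label{reg}
\sigma_\pi(B)\gamma:\N_\pi\longrightarrow\V_\pi^\infty\otimes\bigoplus_j(F_j)_y
\end{equation}
is bijective for all $y\in N$ and all such $\pi$. For $r=1$, $\pi$ is a nonzero covector of $N$ and this is the Shapiro--Lopatinskii condition.

\subsection{Statement of results}
Let $L^2_a(N)$ be the Sobolev spaces of the filtered manifold $N$. Let $\Hf$ be the completion of $C^\infty(M,E)$ for the norm
\[
\|u\|_\Hf^2=\sum_D\|Du\|^2_{L^2(M)}+\sum_{k<m}\|\gamma_ku\|^2_{L^2_{m-k-1/2}(N)},
\]
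where $D$ runs over a finite set of generators of the module of differential operators of order at most $m$. Put $\Hf'=L^2(M,F)\oplus\bigoplus_jL^2_{m-m_j-1/2}(N,F_j)$.

In Section~\ref{tg} we set up semiclassical families of operators on $M$ and $N$. In Section~\ref{cal} we use them to show that the Calder\'on projector of $P$ is a filtered pseudodifferential operator, whose symbol projects onto $\gamma\N_\pi$. Theorem~\ref{fred}, in Section~\ref{fp}, then says that {\em $\A:\Hf\to\Hf'$ is Fredholm if and only if $\A$ is regular}. In that case solutions with smooth data are smooth up to the boundary, and the maximal estimate holds.

Atiyah and Bott compute the index by deforming the matrix polynomial in the normal covariable. No such polynomial is available here, because $X$ does not commute with the tangential derivatives, even at the level of symbols. We use instead the idea by which Melo, Nest and Schrohe \cite{MNS} computed the K-theory of Boutet de Monvel's algebra. They showed that its boundary symbols consist of multiplication operators and an ideal built from the algebra ${\mathfrak T}_0$ of Wiener--Hopf operators with symbols vanishing at infinity. Since $K_*({\mathfrak T}_0)=0$, this ideal can be discarded in K-theory.

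In Section~\ref{kt} we obtain an extension of symbol algebras
\begin{equation}\label{ext}
0\longrightarrow C^*(G\dot M)\longrightarrow\Sigma\longrightarrow\Wf\longrightarrow0,
\end{equation}
in which $\Wf$ consists of Wiener--Hopf operators on the half-spaces of the groups $G_y$. Its K-theory again vanishes, and this gives an isomorphism $\tau:K_0(\Sigma)\to K^0(T^*\dot M)$ (Theorem~\ref{kth}). In Section~\ref{ix} we attach to the principal symbols of a regular problem a class $[\sigma(\A)]\in K_0(\Sigma)$, and we prove (Theorem~\ref{index}) that
\begin{equation}\label{main}
\ind\A=\ind_t\big(\tau[\sigma(\A)]\big),
\end{equation}
where $\ind_t$ is the topological index of Atiyah and Singer. An analogue of the Atiyah--Bott obstruction follows. As in the closed case, $\tau$ involves the inverse of a Connes--Thom isomorphism.

In Section~\ref{ct} we treat second order operators on contact three-manifolds. We determine when a regular boundary condition exists, and we find the index of the Dirichlet problem.

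\subsection{Related results}
On closed manifolds, besides \cite{vE1,BvE,Mo1}, there are the index theorems of Ewert \cite{Ew} and of Goffeng and Kuzmin \cite{GK}. Filtrations of nonconstant rank are covered by Androulidakis, Mohsen and Yuncken \cite{AMY} and by Mohsen \cite{Mo2}. We do not treat those.

With boundary, the Dirichlet problem for sums of squares goes back to Kohn and Nirenberg \cite{KN} and Derridj \cite{De}. Jerison \cite{Je} constructed Poisson kernels for the Kohn Laplacian on the Heisenberg group. He also showed that smoothness can fail at characteristic points, which is why these are excluded here. Street \cite{St} has begun a general theory of maximally subelliptic boundary problems, with function spaces and trace theorems near noncharacteristic points. We know of no earlier Fredholm criterion for general boundary conditions on filtered manifolds, and of no index theorem for such problems, even on contact manifolds. Recent work on the index of boundary problems, such as \cite{ESS}, concerns elliptic operators.

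Several parts of our argument have models in the elliptic case. The reduction to the boundary is that of Calder\'on and Seeley \cite{Se}; see also \cite{Ho}. Melo, Schick and Schrohe \cite{MSS} derived Boutet de Monvel's index theorem from \cite{MNS}. Aastrup, Nest and Schrohe \cite{ANS} gave the semiclassical version of that argument, and Section~\ref{kt} follows their scheme. Blow-up groupoids were related to Boutet de Monvel's calculus by Debord and Skandalis \cite{DS}. The link between Wiener--Hopf extensions and the Connes--Thom isomorphism is due to Rieffel \cite{Ri}.

\subsection{The calculus without boundary}\label{calc}
We use the calculus of van Erp and Yuncken \cite{vEY}. The tangent groupoid $\T\Omega$ is the union of the pair groupoids $\Omega\times\Omega\times\{\e\}$, $\e>0$, and of $G\Omega$, placed at $\e=0$. If $V_i$ is a local frame adapted to the filtration, with orders $w_i$, a chart is given by
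\begin{equation}\label{chart}
(x,\xi,\e)\mapsto\Big(x,\exp\big(\textstyle\sum\e^{w_i}\xi_iV_i\big)x,\e\Big),\qquad(x,\xi,0)\mapsto\exp\xi\in G_x.
\end{equation}
The measures $\e^{-\kappa}dx'$, with $\kappa=\sum w_i$, extend to a smooth Haar system.

A {\em fibered distribution} is a continuous map $C^\infty(\T\Omega)\to C^\infty(\Omega\times[0,\infty))$ which is linear over the functions of $(x,\e)$. It is determined by the family of operators $A_\e$, $\e>0$, of which it gives the Schwartz kernels. The space $\bP^k(\Omega)$ consists of the properly supported ones for which $A_{\lambda\e}-\lambda^kA_\e$ is smooth on $\T\Omega$ for every $\lambda>0$. The pseudodifferential operators of order $k$ are their values at $\e=1$. (In \cite{vEY}, $\e$ is real. Keeping only $\e\geq0$, as in \cite{AMY,GK}, gives the same operators.) A differential operator $D$ of order $k$ gives the family $\e^kD$. We use the same letter for an operator and for a family extending it. The following facts are from \cite{vEY,DH}, which build on \cite{CGGP}; for the last sentence of (C4) see \cite{Ew,AMY}.

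\begin{itemize}
\item[(C1)] The calculus is closed under products and adjoints. If $A\in\bP^k$ and $A_1$ has order $k-1$, then $A$ is the sum of a smooth family and an element of $\e\bP^{k-1}$. Families of sufficiently negative order have any prescribed finite smoothness. By iteration, $A$ is smooth if $A_1$ is smoothing.
\item[(C2)] Let $a$ be the restriction of $A\in\bP^k$ to $G_x$, and let $\pi$ be nontrivial and irreducible. The symbol $\sigma_\pi(A)=\lim_{\lambda\to\infty}\lambda^{-k}\pi(\delta_{\lambda*}a)$ exists on $\V_\pi^\infty$. It respects products and adjoints and vanishes on operators of lower order.
\item[(C3)] If all $\sigma_\pi(A)$ are injective on smooth vectors, then $A$ has a properly supported left parametrix of order $-k$.
\item[(C4)] Operators of order zero are locally bounded on $L^2$. On a closed manifold there is a Sobolev scale $L^2_a$ with order-reducing operators, so (C3) also applies to matrices of mixed orders. On operators of order zero, each $\sigma_\pi$ extends to a representation of their norm closure modulo compact operators.
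\end{itemize}
We omit vector bundles from the notation when no confusion can result.

\section{The tangent groupoid with boundary}\label{tg}

The function $\ell(x,x',\e)=(t(x')-t(x))/\e$ extends to a smooth homomorphism $\ell:\T\Omega\to\R$. Near $N$ we may take $V_1=X$ and $V_it=0$ for $i>1$ in (\ref{chart}), and then $\ell=\xi_1$. Hence $\T N$ is the closed Lie subgroupoid defined by $x\in N$ and $\ell=0$.

Let $Z$ be the closure of $\{(x,\e,t(x)/\e):\e>0\}$ in $\Omega\times[0,\infty)\times[-\infty,\infty]$, and call the last coordinate $s$. This is the blow-up of $N\times\{0\}$ in $\Omega\times[0,\infty)$, a manifold with corners. Near the new face it has coordinates $(y,s,\e)$ for finite $s$, and $(y,|t|,1/|s|)$ near $s=\pm\infty$. An element $\eta\in\T\Omega$ with endpoints $(x,\e)$ and $(x',\e)$ acts on $Z$ by
\[
(x,\e,s)\eta=(x',\e,s+\ell(\eta)).
\]
This action is smooth, since $1/s$ is sent to $(1/s)/(1+\ell(\eta)/s)$.

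Let $\G=\{(z,\zeta)\}$ be the action groupoid. Its points with $\e>0$ are again the triples $(x,x',\e)$, and they are dense. We regard $s=s(z)$ as a function on $\G$ and put
\[
\G_+=\{s\geq0\},\qquad\G_0=\{s=0\}.
\]
The groupoid $\T\Omega$ acts smoothly on $\G$ by $(z,\zeta)\eta=(z\eta,\eta^{-1}\zeta)$. So $A\in\bP^k(\Omega)$ acts on $C^\infty(\G)$, the value $Au(w)$ being the pairing of $A$ with $\eta\mapsto u(w\eta)$. For $\e>0$ this is $A_\e$ applied in the variable $x$. In the same way $\bP^k(N)$ acts on $C^\infty(\G_0)$. Both actions preserve compactness of supports. In particular $\e X$ is a smooth vector field on $\G$, tangent to the orbits, and
\begin{equation}\label{Xs}
(\e X)s=1\quad\text{near }\G_0.
\end{equation}

Consider families $(A_\e)_{\e>0}$ of continuous operators on $C^\infty(M)\oplus C^\infty(N)$. We call such a family {\em admissible} if, applied in the variable $x$, it maps $C^\infty(\G_+)\oplus C^\infty(\G_0)$ into itself and preserves compactness of supports. The admissible families form an algebra $\M$. It contains $\bP^k(N)$, the families of differential operators on $M$, and the traces $\gamma_{k,\e}u=(\e X)^ku|_N$.

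Adjoints will refer to the measure $\mu_\e$ on $M\sqcup N$ which is $\e^{-\kappa}dx$ on $M$ and $\e^{1-\kappa}dy$ on $N$. Let $\D$ be the $*$-algebra of admissible families having an admissible formal adjoint.

We call a family {\em smoothing} if each of its four entries has a kernel, with respect to $\mu_\e$, which is the restriction of some $k\in C^\infty(\G)$ whose support is compact over bounded sets of $\e$. Let $\J$ be the space of these families, and let $\equiv$ denote equality modulo $\J$. The smoothing families from $N$ to $N$ are exactly the properly supported smooth families on $\T N$. We say that $A\in\M$ has {\em degree} $k$ if $A_{\lambda\e}\equiv\lambda^kA_\e$ for all $\lambda>0$.

\begin{lem}\label{ideal}
{\em (i)} $\J$ is a left ideal of $\M$ and a two-sided $*$-ideal of $\D$.

{\em (ii)} An admissible family from $N$ to $N$ of degree $k$ belongs to $\bP^k(N)$.
\end{lem}
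\pf (i) At $w=(z,\zeta)$, a smoothing family acts by integrating $k(z,\eta)u(w\eta)$ over $\{\eta:s(w\eta)\geq0\}$ with the Haar measure, or over $\{\eta:s(w\eta)=0\}$ with the Haar measure divided by $ds$. By (\ref{Xs}), zero is a regular value of $\eta\mapsto s(w\eta)$. Both integrals are therefore smooth in $w$, and $\J\subset\M$. Inversion is a diffeomorphism of $\G$, so $\J^*=\J$. If $J\in\J$ has kernel $k$ and $A\in\M$, then $AJ$ has kernel $Ak$, so $AJ\in\J$. Taking adjoints gives $\J\D\subset\J$.

(ii) Given $\varphi\in C^\infty(\T N)$, extend $\eta\mapsto\varphi(\eta^{-1})$ from the closed submanifold $\T N$ to $\G_0$, apply $A$, and restrict to the units. The result is smooth on $N\times[0,\infty)$, and for $\e>0$ it equals $A_\e(\varphi(y,\cdot,\e))(y)$. So it is independent of the extension and linear over the functions of $(y,\e)$. By the closed graph theorem it depends continuously on $\varphi$. Thus $A$ is a fibered distribution. Since it is continuous on all of $C^\infty(\T N)$ and $N$ is compact, its support is compact over bounded sets of $\e$. The condition on the degree is now the definition of $\bP^k(N)$. \eop

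Degrees add under products in $\D$. Because of the extra factor $\e$ in $\mu_\e$ on $N$, taking the adjoint lowers the degree of a family from $N$ to $M$ by one, and raises that of a family from $M$ to $N$ by one.

\section{The Calder\'on projector}\label{cal}

Write $e^+$ for extension by zero from $M$, $r^+$ for restriction to $\dot M$, and $A_+=r^+Ae^+$. Let $\gamma^*$ be the adjoint of $\gamma$ on $C^\infty(\Omega)$. Its values are distributions supported on $N$.

\begin{lem}\label{green}
For every differential operator $D$ of order at most $m$, with family $\e^mD$, there is a matrix $\Theta_D$ of differential families on $N$ such that
\begin{equation}\label{gr}
De^+u=e^+Du+\gamma^*\Theta_D\gamma u,\qquad u\in C^\infty(M).
\end{equation}
The matrix $\Theta=\Theta_P$ has an inverse of the same kind.
\end{lem}
\pf Call an operator on the collar tangential if it commutes with $t$. The commutator of $X$ with a tangential operator is tangential. So near $N$ we can write $D=\sum_{k\leq m}(\e X)^kA_k$, with $A_k$ tangential of order $m-k$. The $A_k$ commute with $e^+$, and
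\[
(\e X)^ke^+u=e^+(\e X)^ku+\sum_{j+l=k-1}(-1)^j\gamma_j^*\gamma_lu.
\]
Moreover $\gamma_lA_k$ is a combination of $\gamma_0,\dots,\gamma_l$ whose coefficients are differential families on $N$. This gives (\ref{gr}), with
\begin{equation}\label{tri}
(\Theta_D)_{ji}=0\ \text{ for }i+j\geq m,\qquad(\Theta_D)_{ji}=(-1)^jA_m|_N\ \text{ for }i+j=m-1.
\end{equation}
For $D=P$, the Rockland condition at the character $e^{i\ell}$ of $G_y$ says that $A_m(y)$ is invertible. The last claim follows from (\ref{tri}). \eop

By (C1) and (C3) there is $Q\in\bP^{-m}(\Omega)$ with $QP=1-R$ and $PQ=1-R'$, where $R$ and $R'$ are smooth on $\T\Omega$. Then $R_+$ and $R'_+$ lie in $\J$. We define
\[
K=(K_0,\dots,K_{m-1})=r^+Q\gamma^*\Theta .
\]
The next lemma takes the place of the transmission property.

\begin{lem}\label{trans}
The families $Q_+$, $K$ and $\gamma Q_+$ belong to $\D$.
\end{lem}
\pf Let $f\in C^\infty(\G_+)$ and $g\in C^\infty(\G_0)^m$. By (\ref{Xs}), the flow of $\e X$ identifies a neighborhood of $\G_0$ in $\G$ with one of $\G_0\times\{0\}$ in $\G_0\times\R$. There $P=\sum\partial_s^kA_k$, where the $A_k$ differentiate only along $\G_0$ and $A_m$ is an invertible matrix. So the Cauchy problem $Pv=f$, $\gamma v=g$ has a unique solution in formal power series in $s$. By Borel's lemma there is $v\in C^\infty(\G_+)$ such that $\gamma v=g$ and $Pv-f$ is flat along $\G_0$. We may take $v$ compactly supported if $f$ and $g$ are.

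The function $h=e^+(Pv-f)$ is smooth on $\G$. For $\e>0$, (\ref{gr}) gives $e^+f+\gamma^*\Theta g=Pe^+v-h$. Applying $r^+Q$, we get
\begin{equation}\label{borel}
Q_+f+Kg=v-R_+v-r^+Qh.
\end{equation}
The right-hand side is smooth on $\G_+$. For fixed $\e$ this also shows that $Q_+$ and $K$ map smooth sections into $C^\infty(M)$, continuously by the closed graph theorem. Hence $Q_+$ and $K$ are admissible.

The same argument applies to $P^*$ and $Q^*$, and gives admissible families $(Q^*)_+$ and $\hat K=r^+Q^*\gamma^*\Theta_{P^*}$. Clearly $(Q_+)^*=(Q^*)_+$. The identity
\[
\langle Kg,f\rangle=\langle g,\Theta^*\gamma(Q^*)_+f\rangle
\]
holds by definition for $f\in C_c^\infty(\dot M)$. Both sides are continuous in $f\in C^\infty(M)$ for the $L^2$-norm. For the right-hand side this follows from the one-dimensional Sobolev inequality, since $X^kQ^*$ is locally $L^2$-bounded for $k\leq m$. So $K^*=\Theta^*\gamma(Q^*)_+$ is admissible. Symmetrically, $\hat K\in\D$ and $\gamma Q_+=(\Theta_{P^*}^*)^{-1}\hat K^*\in\D$. \eop

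\begin{pro}\label{calderon}
Let $C=\gamma K$. Then $C_{jk}\in\bP^{j-k}(N)$, and
\begin{equation}\label{ids}
Q_+P+K\gamma=1-R_+,\qquad PQ_+\equiv1,\qquad PK\equiv0,\qquad KC\equiv K,\qquad C^2\equiv C.
\end{equation}
\end{pro}
\pf Let $W$ be any properly supported smooth family on $\T\Omega$. The adjoint of $r^+W\gamma^*\Theta$ is $\Theta^*\gamma(W^*)_+$, which lies in $\J$ by Lemma~\ref{ideal}. Hence
\begin{equation}\label{sm}
r^+W\gamma^*\Theta\in\J.
\end{equation}

Put $\Lambda_\lambda=\mathrm{diag}(1,\lambda,\dots,\lambda^{m-1})$, so that $\gamma_{\lambda\e}=\Lambda_\lambda\gamma_\e$. Since $\gamma$ is surjective, (\ref{gr}) gives $(\gamma^*\Theta)_{\lambda\e}=\lambda^m(\gamma^*\Theta)_\e\Lambda_\lambda^{-1}$. Therefore
\begin{equation}\label{scale}
K_{\lambda\e}\Lambda_\lambda=r^+(\lambda^mQ_{\lambda\e})(\gamma^*\Theta)_\e .
\end{equation}
By (\ref{sm}), the right-hand side is congruent to $K_\e$. So $K_k$ has degree $-k$, and the admissible family $C_{jk}=\gamma_jK_k$ has degree $j-k$. Lemma~\ref{ideal}(ii) gives the first claim.

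The first identity in (\ref{ids}) is $r^+Q$ applied to (\ref{gr}). Next, $PQ_+=1-R'_+$, and $PK=-r^+R'\gamma^*\Theta\in\J$. Multiplying the first identity on the right by $K$ gives $KC-K=-R_+K-Q_+(PK)$. This lies in $\J$ because $K\in\D$. Applying $\gamma$ gives $C^2\equiv C$. \eop

Put $\Hf_N=\bigoplus_{k<m}L^2_{m-k-1/2}(N)$. By definition, $\gamma:\Hf\to\Hf_N$ is bounded.

\begin{lem}\label{bounded}
At $\e=1$, the operators $Q_+:L^2(M)\to\Hf$ and $K:\Hf_N\to\Hf$ are bounded.
\end{lem}
\pf Let $D$ have order at most $m$. Then $DQ_+=(DQ)_+$ is bounded on $L^2(M)$ by (C4). The family $\gamma_kQ_+\in\D$ has degree $k-m$. By Lemma~\ref{ideal}(ii), $(\gamma_kQ_+)(\gamma_kQ_+)^*$ is a pseudodifferential operator of order $2(k-m)+1$ on $N$. So $(\gamma_kQ_+)^*$ is bounded from $L^2_{k-m+1/2}(N)$ to $L^2(M)$, and by duality $\gamma Q_+:L^2(M)\to\Hf_N$ is bounded.

By (\ref{gr}), $DK$ has the admissible adjoint $K^*D^*-C^*\Theta_D^*\gamma$. Thus $DK_k\in\D$, and it has degree $m-k$. Hence $(DK_k)^*DK_k$ is pseudodifferential of order $2(m-k)-1$, and $DK:\Hf_N\to L^2(M)$ is bounded. Finally $\gamma K=C$ is bounded on $\Hf_N$. \eop

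\begin{pro}\label{symbol}
For every nontrivial irreducible representation $\pi$ of $G'_y$, the map $\gamma$ is injective on $\N_\pi$, and $\sigma_\pi(C)$ is a projection onto $\gamma\N_\pi$.
\end{pro}
\pf Write $p=p_y$. The smooth vectors of $\rho$ are the $u\in C^\infty(\R,\V_\pi^\infty)$ for which all $\rho(D)u$ are square integrable, and $\gamma$ is continuous on them \cite{Po}. Call this Fr\'echet space $\V_\rho^\infty$.

We first invert $\rho(p)$. Let $j$ be the largest degree in which $\pi$ does not vanish on $\g'_y$, and choose $Y\in\g'_y$ of degree $j$ with $\pi(Y)\neq0$. All brackets of $Y$ with elements of $\g_y$ lie in $\g'_y$ and have higher degree. By Schur's lemma and (\ref{rho}), $\rho(Y)$ is a nonzero scalar $c$. Let $\phi$ be a compactly supported smooth density on $G_y$, and let $D\in U(\g_y)$ be homogeneous of degree $d$. For every $n$,
\begin{equation}\label{decay}
\rho(D)\rho(\delta_{\lambda*}\phi)=c^{-n}\lambda^{-nj-d}\rho\big(\delta_{\lambda*}(Y^nD*\phi)\big).
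\end{equation}
So $\rho(\delta_{\lambda*}\phi):L^2(\R,\V_\pi)\to\V_\rho^\infty$ decays faster than any power of $\lambda$.

Let $q_\lambda$, $r_\lambda$ and $r'_\lambda$ be the restrictions to $G_y$ of the families $\lambda^mQ_{\lambda\e}$, $R_{\lambda\e}$ and $R'_{\lambda\e}$. Then $q_\lambda p=1-r_\lambda$ and $pq_\lambda=1-r'_\lambda$. Here $r_\lambda=\delta_{\lambda*}r_1$, $r'_\lambda=\delta_{\lambda*}r'_1$, and $q_{2\lambda}-q_\lambda=\lambda^m\delta_{\lambda*}(q_2-q_1)$, with $q_2-q_1$ smooth. By (\ref{decay}), $\rho(q_\lambda)$ converges on $\V_\rho^\infty$ along $\lambda=2^n$, and the limit is a two-sided inverse of $\rho(p)$.

The orbit in $\G$ of the unit at $(y,0,0)\in Z$ is $G_y$, acted on by right translations. On it $s=\ell$. By (\ref{scale}), the parametrix $\lambda^mQ_{\lambda\e}$ has the Calder\'on family $\Lambda_\lambda^{-1}C_{\lambda\e}\Lambda_\lambda$. Let $c_\lambda$ be its restriction to $G'_y$. Restricting (\ref{borel}) to the orbit, we find
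\begin{equation}\label{fiber}
c_\lambda g=\gamma\big(v-r_\lambda e^+v-q_\lambda e^+pv\big).
\end{equation}
Here $v$ may be any smooth function on $\{\ell\geq0\}\subset G_y$ with $\gamma v=g$ and $pv$ flat along $G'_y$. Indeed, two choices differ by a flat function, for which the right-hand side vanishes.

Now let $g\in(\V_\pi^\infty\otimes E_y)^m$. By Borel's lemma there is $v\in C_c^\infty([0,\infty),\V_\pi^\infty\otimes E_y)$ with $\gamma v=g$ and $\rho(p)v$ flat at $0$. Then $h=e^+\rho(p)v$ is a smooth vector of $\rho$. Apply (\ref{fiber}) to the functions $g'\exp(sX)\mapsto\langle\pi(g')v(s),\xi\rangle$, where $g'\in G'_y$ and $\xi\in\V_\pi$. This gives
\[
\pi(c_\lambda)g=\gamma\big(v-\rho(r_\lambda)e^+v-\rho(q_\lambda)h\big).
\]
Letting $\lambda=2^n\to\infty$, we obtain
\begin{equation}\label{sigC}
\sigma_\pi(C)g=\gamma u,\qquad u=v-r^+\rho(p)^{-1}h\in\N_\pi .
\end{equation}

Suppose that $g=\gamma u_0$ with $u_0\in\N_\pi$. The formal solution is unique, so $v-u_0$ is flat at $0$. Hence $e^+(v-u_0)$ is a smooth vector, and $\rho(p)$ maps it to $h$. It follows that $u=u_0$. So $\sigma_\pi(C)$ is the identity on $\gamma\N_\pi$. If $g=0$ we may take $v=0$, and then $u_0=0$. \eop

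\section{The Fredholm property}\label{fp}

\begin{lem}\label{tfae}
The following are equivalent.
\begin{itemize}
\item[(a)] $\A$ is regular.
\item[(b)] All symbols of $\binom{BC}{1-C}$ and of $(BC)^*$ are injective on smooth vectors.
\item[(c)] There is a matrix $S$, with $S_{kj}\in\bP^{k-m_j}(N)$, such that $BCS\equiv1$ and $SBC\equiv C$.
\end{itemize}
\end{lem}
\pf By Proposition~\ref{symbol}, (a) says that $\sigma_\pi(B)$ is bijective on the range of $\sigma_\pi(C)$. So (a) implies (b), and (c) implies (a).

Assume (b). By (C3) and (C1) there are families with $S'BC+S''(1-C)\equiv1$ and $BCS'''\equiv1$. Multiplying the first relation on the right by $C$ gives $S'BC\equiv C$. Put $S=CS'''$. Then $BCS\equiv1$ and $S\equiv S'BCS'''\equiv S'$, so $SBC\equiv C$. \eop

Let $\iota=\binom1\gamma$ be the admissible family $u\mapsto(u,\gamma u)$.

\begin{pro}\label{param}
If $\A$ is regular, there are $\Rc\in\D$, with $\iota\Rc\in\D$, and $L,L'\in\J$ such that
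\begin{equation}\label{par}
\Rc\A=1-L\iota,\qquad\A\Rc=1-L'.
\end{equation}
At $\e=1$, $\Rc$ is bounded from $\Hf'$ to $\Hf$.
\end{pro}
\pf Put $\Rc(f,g)=Q_+f+KS(g-B\gamma Q_+f)$. Then $\Rc$ and $\gamma\Rc$ lie in $\D$ by Lemma~\ref{trans} and Proposition~\ref{calderon}, and $\Rc$ is bounded by Lemma~\ref{bounded}. The relations $PQ_+\equiv1$, $PK\equiv0$ and $BCS\equiv1$ give $\A\Rc\equiv1$.

Applying $\gamma$ to the first identity in (\ref{ids}) gives $\gamma-\gamma Q_+P=C\gamma+\gamma R_+$. Hence
\[
\Rc\A=Q_+P+KSBC\gamma+KSB\gamma R_+=1-R_++KSB\gamma R_++(KSBC-K)\gamma .
\]
Since $KSBC\equiv KC\equiv K$, this has the form $1-L\iota$. \eop

\begin{thm}\label{fred}
The operator $\A:\Hf\to\Hf'$ is Fredholm if and only if $\A$ is regular. In that case every $u\in\Hf$ with $\A u$ smooth belongs to $C^\infty(M,E)$, the operator (\ref{bvp}) is Fredholm with the same index, and
\[
\|u\|_\Hf\leq c\,\big(\|\A u\|_{\Hf'}+\|u\|_{L^2(M)}\big).
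\]
\end{thm}
\pf We work at $\e=1$. Let $\A$ be regular. The operators $L\iota$ and $L'$ map $\Hf$ and $\Hf'$ continuously into smooth sections, so they are compact. Thus (\ref{par}) gives the Fredholm property and the smoothness of $u=\Rc\A u+L\iota u$. It also shows that every element of $\Hf'$ is congruent to a smooth one modulo $\A\Hf$. So the kernel and the cokernel are the same as for (\ref{bvp}). The estimate holds because the range is closed and the kernel is a finite-dimensional space of smooth sections.

Conversely, let $(\Rc_1,\Rc_2):\Hf'\to\Hf$ be an inverse of $\A$ modulo compact operators, and put $S=\gamma\Rc_2$. We compute modulo compact operators, using (\ref{ids}) and Lemma~\ref{bounded}. From $\A K=\binom0{BC}$ we get $\Rc_2BC=K$, so $SBC=C$. From $P\Rc_2=0$ we get $\Rc_2=K\gamma\Rc_2$, so $BCS=B\gamma\Rc_2=1$. Hence $\binom{BC}{1-C}$ and $(BC)^*$ are left invertible modulo compact operators. By (C4) their symbols are injective, and Lemma~\ref{tfae} applies. \eop

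\begin{cor}\label{dir}
Let $m=2l$. Suppose that for $P$ and for $P^*$, and for all $\pi$, no nonzero element of $\N_\pi$ satisfies $u(0)=\dots=u^{(l-1)}(0)=0$. Then the Dirichlet problem $u\mapsto(Pu,\gamma_0u,\dots,\gamma_{l-1}u)$ is regular.
\end{cor}
\pf Let ${\mathcal C}^\pm$ be the spaces of Cauchy data of the solutions of $\rho(p_y)u=0$ on $\pm s\geq0$, subject to the same integrability condition as $\N_\pi$. Define $\hat{\mathcal C}^\pm$ likewise for $P^*$. In (\ref{sigC}), $\rho(p)^{-1}h$ is a solution on $s\leq0$. So every smooth vector lies in ${\mathcal C}^++{\mathcal C}^-$, and also in $\hat{\mathcal C}^++\hat{\mathcal C}^-$. With $\theta=\sigma_\pi(\Theta)$, integration by parts gives $\theta{\mathcal C}^\pm\perp\hat{\mathcal C}^\pm$. Since $\theta$ is invertible, a smooth vector orthogonal to $\theta{\mathcal C}^+$ has no component in $\hat{\mathcal C}^-$.

By Lemma~\ref{tfae}(b), we must show that a smooth vector $\phi=(\phi_0,\dots,\phi_{l-1},0,\dots,0)$ orthogonal to ${\mathcal C}^+$ is zero. Write $\phi=\theta^*g$. Then $g\in\hat{\mathcal C}^+$, and (\ref{tri}) gives $g_0=\dots=g_{l-1}=0$. So $g=0$. \eop

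This applies, for instance, to the sub-Laplacian of any equiregular sub-Riemannian manifold. If $u\in\N_\pi$ and $u(0)=0$, integration by parts shows that $\rho(V)u=0$ for all $V\in H^1_y$. Taking $V=X$ gives $u=0$.

\section{K-theory}\label{kt}

Let $\dot\G$ be the reduction of $\G$ to the set of units $\{s>0,\ \e\leq1\}$. This set is the union of three invariant pieces:
\begin{itemize}
\item $\dot M\times(0,1]$, over which $\dot\G$ is a family of pair groupoids;
\item $\dot M$, placed at $\e=0$ and $s=\infty$, over which it is $G\dot M$;
\item the closed set $N\times(0,\infty]$, placed at $\e=0$, on which $G_y$ acts by $s\mapsto s+\ell$.
\end{itemize}
Each of these groupoids is amenable, so $\dot\G$ is amenable. Put $\Bf=C^*(\dot\G)$. Since $\dot\G$ is Hausdorff and $\{\e>0\}$ is dense, $\Bf$ is an algebra of families $(A_\e)_{0<\e\leq1}$ of compact operators on $L^2(M)$, with the supremum norm.

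Let $\Sigma$ be the C$^*$-algebra of the restriction to $\e=0$, and $\Wf$ that of the third piece. Together with $C^*(G\dot M)$ they form the extension (\ref{ext}). We call $\Wf$ the {\em algebra of boundary symbols}. For $r=1$ it is $C_0(T^*N)\otimes{\mathfrak T}_0$, and the next lemma is then the vanishing result on which \cite{MNS} rests.

\begin{lem}\label{vanish}
$K_0(\Wf)=K_1(\Wf)=0$.
\end{lem}
\pf The bundle $G\Omega|_N$ acts on $N\times(-\infty,\infty]$, and the open set $\{s>0\}$ meets every orbit. So $\Wf$ is Morita equivalent to the C$^*$-algebra of this action. The section $X$ splits $G\Omega|_N$ as a semidirect product $GN\rtimes\R$, in which $GN$ acts trivially on $s$. That C$^*$-algebra is therefore
\[
\big(C_0(-\infty,\infty]\otimes C^*(GN)\big)\rtimes\R .
\]
The algebra in parentheses is contractible. By the Connes--Thom isomorphism \cite{Co1}, the crossed product has no K-theory. \eop

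A Lie groupoid ${\mathcal H}$ with Lie algebroid ${\mathfrak h}$ has an analytic index map $K^i({\mathfrak h}^*)\to K_i(C^*({\mathcal H}))$, which commutes with restriction to closed invariant submanifolds \cite{MP}. For a pair groupoid it is the analytic index of Atiyah and Singer, and hence equals $\ind_t$ (\cite{AS}; \cite{Co2}, II.5). For a smooth bundle of simply connected nilpotent groups it is an isomorphism \cite{Ni}. The algebroid of $G\dot M$ is the graded bundle of $T\dot M$, which is isomorphic to $T\dot M$, canonically up to homotopy. So we have the Connes--Thom isomorphism
\[
\beta:K^i(T^*\dot M)\longrightarrow K_i(C^*(G\dot M)).
\]
Lemma~\ref{vanish} and the six-term sequence of (\ref{ext}) now give:

\begin{thm}\label{kth}
The inclusion $j:C^*(G\dot M)\to\Sigma$ induces isomorphisms in K-theory. Consequently $\tau=\beta^{-1}j_*^{-1}:K_i(\Sigma)\to K^i(T^*\dot M)$ is an isomorphism for $i=0,1$.
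\end{thm}

Let $\mathrm{ev}_0:\Bf\to\Sigma$ and $\mathrm{ev}_1:\Bf\to{\mathfrak K}(L^2(M))$ be the restrictions to $\e=0$ and $\e=1$. The proof of the next lemma uses the double deformation argument of \cite{vE1}.

\begin{lem}\label{deform}
For every $b\in K_0(\Bf)$ we have $\mathrm{ev}_{1*}b=\ind_t(\tau\,\mathrm{ev}_{0*}b)$.
\end{lem}
\pf The kernel of $\mathrm{ev}_0$ is the contractible algebra $C_0(0,1]\otimes{\mathfrak K}(L^2(M))$, so $\mathrm{ev}_{0*}$ is an isomorphism. Put $\xi=\tau\,\mathrm{ev}_{0*}b$.

The reduction of $\dot\G$ to the open set $\{t>0\}$ is $\T\dot M$, with $\e\leq1$. So $C^*(\T\dot M)\subset\Bf$. This inclusion is $j$ at $\e=0$ and the identity at $\e=1$. The algebroid of $\T\dot M$ is a vector bundle over $\dot M\times[0,1]$, which a splitting of the filtration identifies with $T\dot M\times[0,1]$. Extend $\xi$ constantly in $\e$, and let $b'\in K_0(\Bf)$ be the image of its analytic index.

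By naturality, $\mathrm{ev}_{0*}b'=j_*\beta\xi=\mathrm{ev}_{0*}b$ and $\mathrm{ev}_{1*}b'=\ind_t\xi$. The first equality gives $b'=b$, and the second is then the claim. \eop

\section{The index}\label{ix}

We first check that smoothing families, restricted to $\e\leq1$, give elements of $\Bf$. Let $J$ be a smoothing family on $M$. Cut its kernel off to $0\leq s\leq\delta$ in one variable. By (\ref{Xs}), the integrals of the result over that variable are $O(\delta)$, and those over the other variable stay bounded. By the Schur test its norm is $O(\delta^{1/2})$. So $J$ is a norm limit of kernels with compact support in $\dot\G$, and $J\in\Bf$.

For the entries involving $N$, choose a real $\varphi\in C_c^\infty(0,\infty)$ with $\int\varphi^2=1$, supported within the width of the collar. Put $U_\e g(t,y)=\varphi(t/\e)g(y)$. This is an isometry for $\mu_\e$. Both $U$ and $U^*$ are admissible for $\e\leq1$, since they are given by transport and by integration along the flow of $\e X$. We use $U$ to move all summands over $N$ to summands over $M$, and we embed all bundles in trivial ones. Then $\J$ consists of matrices over $\Bf$, and the projections onto the summands are multipliers.

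Let $\A$ be regular, and let $\Rc$, $L$, $L'$ be as in Proposition~\ref{param}. From (\ref{par}) we get $L\iota\Rc=\Rc L'$. Consider the column and the row
\[
V=\begin{pmatrix}\iota L\iota\\ \A\end{pmatrix},\qquad W=\begin{pmatrix}L&\Rc(1+L')\end{pmatrix}.
\]
They satisfy $WV=(L\iota)^2+(1+L\iota)(1-L\iota)=1$. So
\begin{equation}\label{idem}
e=VW=\begin{pmatrix}(\iota L)^2&\iota\Rc L'(1+L')\\ \A L&1-L'^2\end{pmatrix}
\end{equation}
is an idempotent. It is the usual index idempotent (\cite{Co2}, II.9), modified by $\iota$ to absorb the traces in the remainder. Put $e^0=\mathrm{diag}(0,1)$. Since $\J$ is a left ideal of $\M$, we have $e-e^0\in\J$. Thus $[e]-[e^0]\in K_0(\Bf)$, and we define
\[
[\sigma(\A)]=\mathrm{ev}_{0*}\big([e]-[e^0]\big)\in K_0(\Sigma).
\]

\begin{lem}\label{welldef}
The class $[\sigma(\A)]$ depends only on the principal symbols of $P$ and $B$.
\end{lem}
\pf First let $J\in\J$. For $0\leq\vartheta\leq1$, the relations (\ref{par}) remain true for
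\[
\A+\vartheta J\iota,\qquad\Rc,\qquad L-\vartheta\Rc J,\qquad L'-\vartheta J\iota\Rc .
\]
The last two families are smoothing, because $\iota\Rc\in\D$. So (\ref{idem}) gives a path of idempotents, and adding $J\iota$ to $\A$ does not change the class.

Now consider two problems which differ by terms of lower order, each with its own parametrix. By (C1) and the first step, we may assume that their families agree modulo the ideal $\e\M$ of $\M$. The relations (\ref{par}) are affine in $(\Rc,L,L')$. So they hold modulo $\e\M$ along the segment joining the two triples. The matrix in (\ref{idem}) then gives a polynomial path $e_\vartheta\in e^0+\J$ with $e_\vartheta^2-e_\vartheta\in\J\cap\e\M$. Its endpoints agree with the two idempotents modulo $\e\J$.

If $J\in\J\cap\e\M$, then $JJ^*\in\e\J$, and so $\mathrm{ev}_0J=0$. Hence $\mathrm{ev}_0e_\vartheta$ is a path of idempotents. \eop

\begin{thm}\label{index}
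Every regular boundary problem $\A$ for a Rockland operator, on a compact domain $M$ with noncharacteristic boundary in a filtered manifold, satisfies
\[
\ind\A=\ind_t\big(\tau[\sigma(\A)]\big).
\]
\end{thm}
\pf By Lemma~\ref{deform}, the right-hand side is $\mathrm{ev}_{1*}([e]-[e^0])$. This integer is the Fredholm index of $e^0:\operatorname{ran}e\to\operatorname{ran}e^0$, taken at $\e=1$ on $L^2$-sections.

The same index is obtained on smooth sections. Indeed, if $w=ew$ and $e^0w$ is smooth, then $w=e^0w+(e-e^0)w$ is smooth. Moreover, every $w'=e^0w'$ differs from $e^0ew'$ by a smooth section.

On smooth sections, $V$ is a bijection from $C^\infty(M,E)$ onto the range of $e$, and $e^0V=\A$. So the index is that of (\ref{bvp}). \eop

Restricting to $s=\infty$ gives a homomorphism $\Sigma\to C^*(G\Omega|_M)$, which kills all entries involving $N$. It sends $e$ to the index idempotent of $p_x$ and its parametrix. So it sends $[\sigma(\A)]$ to the usual symbol class $[\sigma(P)]$.

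\begin{cor}\label{obs}
If $P$ admits a regular boundary condition, then the restriction of $[\sigma(P)]$ to the boundary vanishes in $K_0(C^*(G\Omega|_N))\simeq K^1(T^*N)$.
\end{cor}
\pf The homomorphism $\Sigma\to C^*(G\Omega|_N)$ factors through $\Wf$. \eop

\section{Contact three-manifolds}\label{ct}

In this section $\Omega$ is a three-manifold with a contact form, $H=H^1$ is the contact plane, and $T$ is the Reeb field. We choose a metric on $H$ whose oriented orthonormal frames satisfy $[X,Y]=T$ modulo $H$. We choose $t$ and $X$ so that, along $N$, $X$ is the first vector of such a frame and $Y$ is tangent to $N$. Let
\[
P_a=\Delta_H+iaT,\qquad a\in C^\infty(\Omega,{\mathbb C}),
\]
where $\Delta_H$ is the sub-Laplacian, with leading part $-X^2-Y^2$. This is a Rockland operator exactly when $a$ omits the odd integers \cite{vE2}, and we assume that it does.

The groups $G'_y$ are abelian. Their nontrivial characters send $Y$ to $i\eta$ and $T$ to $i\mu$, with $(\eta,\mu)\neq0$. Up to dilation they are parametrized by $N\times{\mathbb S}^1$. The model equation is
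\begin{equation}\label{weber}
-u''+(\eta+s\mu)^2u=a\mu u,\qquad s\geq0.
\end{equation}
Its decaying solutions are the multiples of $e^{-|\eta|s}$ for $\mu=0$, and of
\begin{equation}\label{upm}
u_\pm(s)=D_{(\pm a-1)/2}\big(\sqrt2\,(s\pm\eta)\big)
\end{equation}
for $\mu=\pm1$, where $D_\nu$ is Weber's function. By Proposition~\ref{symbol}, these lines form a line bundle $\N$ over $N\times{\mathbb S}^1$.

\begin{pro}\label{exist}
$P_a$ admits a regular boundary condition if and only if $\cos(\pi a/2)$ has a continuous logarithm on $N$.
\end{pro}
\pf Since the $G'_y$ are abelian, every smooth function of $(y,\eta,\mu)$ which is homogeneous for the dilations is a principal symbol. So a regular condition exists exactly when $\N$ is isomorphic to a bundle pulled back from $N$. Near $\mu=0$, the map $u\mapsto u(0)$ trivializes $\N$. Hence the condition is that $\N$ be trivial.

Over the two arcs $\pm\mu>0$, the sections (\ref{upm}) trivialize $\N$. As $z\to+\infty$, locally uniformly in $\nu\neq0,1,2,\dots$, one has (\cite{WW}, 16.5)
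\[
D_\nu(z)\sim z^\nu e^{-z^2/4},\qquad D_\nu(-z)\sim\frac{\sqrt{2\pi}}{\Gamma(-\nu)}\,z^{-\nu-1}e^{z^2/4}.
\]
Go once around ${\mathbb S}^1$: first through $\mu=1$, with $\eta$ decreasing from $+\infty$ to $-\infty$, and then through $\mu=-1$, with $\eta$ increasing. Near the start of each arc, the function $u_\pm(0):N\to{\mathbb C}^\times$ is null-homotopic. Near the end it is homotopic to $1/\Gamma((1\mp a)/2)$. So the clutching function of $\N$ is homotopic to
\[
\frac1{\Gamma\big(\frac{1-a}2\big)\Gamma\big(\frac{1+a}2\big)}=\frac{\cos(\pi a/2)}\pi .
\]
The bundle is trivial exactly when this function is null-homotopic. \eop

So a scalar second order Rockland operator in dimension three may admit no regular boundary condition at all. For scalar second order elliptic operators in that dimension, the Dirichlet problem is always regular.

\begin{pro}\label{dirichlet}
The Dirichlet problem $\A_a$ for $P_a$ is regular if and only if $a(N)$ does not meet $(-\infty,-1]\cup[1,\infty)$.

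Suppose that this holds and that $M$ lies in a closed contact manifold $\hat\Omega$. Let $\chi$ be a cutoff function with values in $[0,1]$, equal to one near $N$ and supported where $a$ avoids these two rays. Put $\tilde a=(1-\chi)a$ on $M$ and $\tilde a=0$ elsewhere. Then $\ind\A_a$ is the index of $P_{\tilde a}$ on $\hat\Omega$.
\end{pro}
\pf Regularity fails exactly when $a(y)$ or $-a(y)$ is a Dirichlet eigenvalue of $-d^2/dx^2+x^2$ on some half-line $(x_0,\infty)$. All these eigenvalues exceed one. The lowest is continuous in $x_0$ and tends to $1$ and to $\infty$ as $x_0\to-\infty$ and $x_0\to+\infty$. This proves the first statement.

The complement of the two rays is star-shaped about $0$. So the Dirichlet problems with coefficients $(1-\vartheta\chi)a$, $0\leq\vartheta\leq1$, are regular. By Theorem~\ref{fred} they form a norm-continuous path of Fredholm operators, and $\ind\A_a=\ind\A_{\tilde a}$.

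Choose a real $\psi\in C_c^\infty(\dot M)$ equal to $\pi/2$ on the support of $\tilde a$. Conjugation by the rotation matrix of angle $\psi$ carries $\A_{\tilde a}\oplus P_0$ to $\A_0\oplus P_{\tilde a}$, where the second summands act on $\hat\Omega$. The error is a first order operator with compact support in $\dot M$, and is therefore compact. Finally, $P_0$ is self-adjoint and $\A_0$ is bijective \cite{De}, so both have index zero. \eop

By van Erp's formula \cite{vE2}, the index in Proposition~\ref{dirichlet} is
\[
\sum_{k\ \mathrm{odd}}\frac k{2\pi i}\int_{\mathcal L}\frac{d\tilde a}{\tilde a-k},
\]
where ${\mathcal L}\subset\hat\Omega$ is the oriented link which he associates with the contact structure.

{\footnotesize
\begin{thebibliography}{99}
\bibitem{ANS} J. Aastrup, R. Nest, E. Schrohe, {\em Index theory for boundary value problems via continuous fields of C$^*$-algebras}, J. Funct. Anal. 257 (2009).
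\bibitem{AMY} I. Androulidakis, O. Mohsen, R. Yuncken, {\em A pseudodifferential calculus for maximally hypoelliptic operators and the Helffer--Nourrigat conjecture}, arXiv:2201.12060.
\bibitem{AB} M. F. Atiyah, R. Bott, {\em The index problem for manifolds with boundary}, in: Differential Analysis (Bombay, 1964), Oxford Univ. Press.
\bibitem{AS} M. F. Atiyah, I. M. Singer, {\em The index of elliptic operators I}, Ann. of Math. 87 (1968).
\bibitem{BvE} P. Baum, E. van Erp, {\em K-homology and index theory on contact manifolds}, Acta Math. 213 (2014).
\bibitem{BdM} L. Boutet de Monvel, {\em Boundary problems for pseudo-differential operators}, Acta Math. 126 (1971).
\bibitem{CGGP} M. Christ, D. Geller, P. G\l owacki, L. Polin, {\em Pseudodifferential operators on groups with dilations}, Duke Math. J. 68 (1992).
\bibitem{Co1} A. Connes, {\em An analogue of the Thom isomorphism for crossed products of a C$^*$-algebra by an action of $\R$}, Adv. Math. 39 (1981).
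\bibitem{Co2} A. Connes, {\em Noncommutative Geometry}, Academic Press, 1994.
\bibitem{DH} S. Dave, S. Haller, {\em Graded hypoellipticity of BGG sequences}, Ann. Global Anal. Geom. 62 (2022).
\bibitem{DS} C. Debord, G. Skandalis, {\em Blow-up constructions for Lie groupoids and a Boutet de Monvel type calculus}, M\"unster J. Math. 14 (2021).
\bibitem{De} M. Derridj, {\em Un probl\`eme aux limites pour une classe d'op\'erateurs du second ordre hypoelliptiques}, Ann. Inst. Fourier 21 (1971).
\bibitem{vE1} E. van Erp, {\em The Atiyah--Singer index formula for subelliptic operators on contact manifolds I, II}, Ann. of Math. 171 (2010).
\bibitem{vE2} E. van Erp, {\em Noncommutative topology and the world's simplest index theorem}, Proc. Natl. Acad. Sci. USA 107 (2010).
\bibitem{vEY} E. van Erp, R. Yuncken, {\em A groupoid approach to pseudodifferential calculi}, J. Reine Angew. Math. 756 (2019).
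\bibitem{Ew} E. Ewert, {\em Pseudodifferential operators on filtered manifolds as generalized fixed points}, J. Noncommut. Geom. 17 (2023).
\bibitem{ESS} E. Ewert, A. Yu. Savin, E. Schrohe, {\em Elliptic boundary value problems and partial group actions}, arXiv:2605.29750.
\bibitem{GK} M. Goffeng, A. Kuzmin, {\em Index theory of hypoelliptic operators on Carnot manifolds}, arXiv:2203.04717.
\bibitem{Ho} L. H\"ormander, {\em The Analysis of Linear Partial Differential Operators III}, Chapter XX, Springer, 1985.
\bibitem{Je} D. Jerison, {\em The Dirichlet problem for the Kohn Laplacian on the Heisenberg group I, II}, J. Funct. Anal. 43 (1981).
\bibitem{KN} J. J. Kohn, L. Nirenberg, {\em Non-coercive boundary value problems}, Comm. Pure Appl. Math. 18 (1965).
\bibitem{MNS} S. T. Melo, R. Nest, E. Schrohe, {\em C$^*$-structure and K-theory of Boutet de Monvel's algebra}, J. Reine Angew. Math. 561 (2003).
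\bibitem{MSS} S. T. Melo, T. Schick, E. Schrohe, {\em A K-theoretic proof of Boutet de Monvel's index theorem for boundary value problems}, J. Reine Angew. Math. 599 (2006).
\bibitem{Mo1} O. Mohsen, {\em Index theorem for inhomogeneous hypoelliptic differential operators}, M\"unster J. Math. 15 (2022).
\bibitem{Mo2} O. Mohsen, {\em On the index of maximally hypoelliptic differential operators}, arXiv:2201.13049.
\bibitem{MP} B. Monthubert, F. Pierrot, {\em Indice analytique et groupo\"{\i}des de Lie}, C. R. Acad. Sci. Paris S\'er. I 325 (1997).
\bibitem{Ni} V. Nistor, {\em An index theorem for gauge-invariant families: the case of solvable groups}, Acta Math. Hungar. 99 (2003).
\bibitem{Po} N. S. Poulsen, {\em On $C^\infty$-vectors and intertwining bilinear forms for representations of Lie groups}, J. Funct. Anal. 9 (1972).
\bibitem{Ri} M. A. Rieffel, {\em Connes' analogue for crossed products of the Thom isomorphism}, Contemp. Math. 10 (1982).
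\bibitem{Se} R. T. Seeley, {\em Singular integrals and boundary value problems}, Amer. J. Math. 88 (1966).
\bibitem{St} B. Street, {\em Function spaces and trace theorems for maximally subelliptic boundary value problems}, preprint, 2025.
\bibitem{WW} E. T. Whittaker, G. N. Watson, {\em A Course of Modern Analysis}, 4th ed., Cambridge Univ. Press, 1927.
\end{thebibliography}

2020 Mathematics Subject Classification: 58J32, 35H20 (58J20, 19K56, 46L80).
}

\end{document}
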